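\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Sh}{\mathbb{S}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[The $A_1$ problem in several parameters]{The Muckenhoupt--Wheeden problem in several parameters: the exact blow-up of weighted weak type estimates for product singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
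We solve the $A_1$ problem for cancellative singular integrals with any number $n$ of parameters. The constant in their weighted weak type $L\log^{n-1}L$ estimate is at most $C[w]_{A_1}\log^n(e+[w]_{A_1})$, and the multiple Hilbert transform attains this growth. For arbitrary weights we prove a Muckenhoupt--Wheeden inequality with a single Orlicz strong maximal function, of order $L(\log\log L)^n$ up to a triple logarithm. The exponent $n$ is optimal. The proof uses two Bellman functions and no sparse domination.
\end{abstract}

\maketitle

\section{Introduction}

Muckenhoupt and Wheeden asked whether the Hilbert transform $H$ maps $L^1(Mw)$ into $L^{1,\infty}(w)$, as the maximal operator does \cite{FS}. The answer is negative, by the work of Reguera \cite{R} and Reguera--Thiele \cite{RT}. Nazarov, Reznikov, Vasyunin and Volberg \cite{NRVV} then refuted the weaker $A_1$ conjecture: the norm of $H\colon L^1(w)\to L^{1,\infty}(w)$ can exceed $[w]_{A_1}$ by a power of its logarithm.

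In one parameter both questions now have sharp answers. The exact growth is $[w]_{A_1}\log(e+[w]_{A_1})$. The upper bound is due to Lerner--Ombrosi--P\'erez \cite{LOP2}, and the lower bound to Lerner--Nazarov--Ombrosi \cite{LNO} (see \cite{IV} for the martingale transform). For arbitrary weights, P\'erez \cite{P} found that $M$ can be replaced by a slightly larger Orlicz maximal operator. Domingo-Salazar, Lacey and Rey \cite{DLR} reduced the bump to $L\log\log L$ times a triple logarithm, and the recent preprint \cite{LL} removes that last factor. Bumps of smaller order than $L\log\log L$ fail \cite{CLO}.

Here we take up these questions for $n$-parameter singular integrals, the model being the multiple Hilbert transform $H^{\otimes n}$ on $\R^n$. From now on rectangles have sides parallel to the axes, $\av f_R$ is the average of $f$ over $R$, and $M$ is the strong maximal operator. The number $[w]_{A_1}$ is the least $Q$ such that $\av w_R\le Q\essinf_Rw$ for all rectangles $R$. The weak type $(1,1)$ fails for $n\ge2$, and its natural substitute is a distributional inequality with the function
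$$
\Phi_n(t):=t\log^{n-1}(e+t).
$$

A dyadic grid on $\R^n$ is a product of $n$ dyadic grids on $\R$, possibly translated and dilated. For a rectangle $K$ of the grid and $i\in\Z_+^n$, let $\ch^iK$ consist of the grid rectangles in $K$ whose $s$-th side is $2^{-i_s}$ times that of $K$. Put $|i|=i_1+\dots+i_n$. A cancellative shift of complexity $(i,j)$ is an operator
$$
\Sh^{ij}f=\sum_K\sum_{I\in\ch^iK}\ \sum_{J\in\ch^jK}a_{IJK}(f,h_I)h_J,\qquad |a_{IJK}|\le\frac{\sqrt{|I||J|}}{|K|},
$$
where $h_I$ is the tensor product of the $L^2$-normalized Haar functions of the sides of $I$. We call $T$ a \emph{cancellative singular integral} if, for some $C_0,\varepsilon>0$ and some shifts built on random grids,
\begin{equation}\label{rep}
(Tf,g)=\sum_{i,j}c_{ij}\,\mathbb E_\omega(\Sh^{ij}_\omega f,g),\qquad |c_{ij}|\le C_02^{-\varepsilon(|i|+|j|)},\qquad f,g\in L^2.
\end{equation}
Multi-parameter martingale transforms are of this form. So is $H^{\otimes n}$, by the representation of $H$ in \cite{Pet} or \cite{Hy}. So are all paraproduct-free Journ\'e operators, by the theorems of Martikainen \cite{Ma} and Ou \cite{Ou}. Below, $C$ and $c$ denote positive constants that depend only on the number of parameters and on $C_0,\varepsilon$.

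\begin{thm}\label{A1}
Let $T$ be a cancellative singular integral on $\R^n$ and let $w\in A_1$. For all $f\in L^2(\R^n)$ and $\la>0$,
$$
w\{|Tf|>\la\}\le C\,[w]_{A_1}\log^n(e+[w]_{A_1})\int\Phi_n\Big(\frac{|f|}\la\Big)\,w.
$$
\end{thm}

Thus the power of the characteristic is $1$ for every $n$, and each parameter costs one logarithm. The theorem follows from an inequality for arbitrary weights. Let $\Theta$ be a Young function, that is, a convex increasing function on $[0,\infty)$, normalized by $\Theta(0)=0$ and $\Theta(1)=1$. Put
$$
M_\Theta w(x):=\sup_{R\ni x}\ \inf\{s>0:\av{\Theta(w/s)}_R\le1\},\qquad
c_\Theta:=1+\sum_{q\ge0}(q+1)^{n-1}\frac{2^{2^q}}{\Theta(2^{2^q})}.
$$

\begin{thm}\label{MW}
Let $T$ be a cancellative singular integral on $\R^n$ and let $c_\Theta<\infty$. For every weight $w$ and all $f\in L^2(\R^n)$, $\la>0$,
\begin{equation}\label{mw}
w\{|Tf|>\la\}\le C\,c_\Theta\int\Phi_n\Big(\frac{|f|}\la\Big)\,M_\Theta w.
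\end{equation}
\end{thm}

For example, one can take $\Theta(t)\asymp t(\log\log t)^n(\log\log\log t)^{1+\gamma}$ for large $t$, with any $\gamma>0$. Neither theorem can be improved in its main term.

\begin{thm}\label{below}
Let $T=H^{\otimes n}$.

1) Let $\varphi_n(Q)$ be the least constant such that $w\{|Tf|>\la\}\le\varphi_n(Q)\int\Phi_n(|f|/\la)w$ for all $f$, $\la$ and all $w$ with $[w]_{A_1}\le Q$. Then $\varphi_n(Q)\asymp Q\log^n(e+Q)$ for $Q\ge1$.

2) If $\Theta(t)=o(t(\log\log t)^n)$ as $t\to\infty$, then \eqref{mw} fails with any finite constant in place of $Cc_\Theta$.
\end{thm}

We do not decide the borderline case $\Theta(t)\asymp t(\log\log t)^n$, and we do not treat operators with paraproducts.

Weighted $L^p$ bounds for product singular integrals go back to R.~Fefferman and Stein \cite{RFS}; see also \cite{HPW}. For the unweighted endpoint theory see \cite{RF} and the recent \cite{BP}. Much less is known about sharp constants. Iteration of one-dimensional bounds, where it applies, costs a power of the characteristic in each variable. The sparse forms used in one parameter do not dominate even the strong maximal function \cite{BCOR}, and the linear $A_2$ bound for that function is false \cite{Le}; see \cite{OR} for upper bounds. For $n\ge2$ we know of no earlier endpoint estimate for singular integrals with the correct power of $[w]_{A_1}$.

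Our substitute for stopping times is a pair of quadratic estimates. The Haar coefficients of $f$ are square summable over the rectangles where $\av{|f|}\le1$. The Haar coefficients of another function $g$ are square summable over the rectangles where $\av{|f|}>1$, provided that $Mg\le1$ wherever $f\ne0$. Both sums are bounded by $C\int\Phi_n(|f|)$, and the size of $g$ elsewhere plays no role. The second estimate is the heart of the paper. In one variable it is an inequality of Caccioppoli type, related to those of Brossard \cite{Br} and Merryfield \cite{Me}. Lemma \ref{two} allows us to iterate it in any number of variables without loss.

The plan of the paper: Sections \ref{first} and \ref{second} contain the two quadratic estimates, each coming from its own Bellman function. In Section \ref{exc} we use them to discard the set where $Mf$ is large. Theorems \ref{MW} and \ref{A1} are proved in Sections \ref{arb} and \ref{a1}. In Section \ref{low} we derive Theorem \ref{below} from the one-dimensional example of \cite{LNO}.

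\section{Unweighted estimate of Haar coefficients}\label{first}

We begin in a finite model. Let $\D$ be the family of dyadic subintervals of $[0,1)$ down to a fixed depth, and call the smallest ones \emph{leaves}. In this model rectangles are members of $\D^d$, functions on $[0,1)^d$ are constant on products of leaves, and sets are unions of such products. No constant will depend on the depth. Scalar functions are real; complex ones are handled by separating real and imaginary parts.

For $J\in\D$ with halves $J_\pm$ put
$$
\Delta_Jg:=\tfrac12(\av g_{J_+}-\av g_{J_-})\ \text{ if $J$ is not a leaf},\qquad \Delta_Jg:=\av g_J\ \text{ if $J$ is a leaf}.
$$
For a rectangle $S$, the functional $\Delta_S$ is the tensor product of those of its sides. Always $|\Delta_Sg|\le\av{|g|}_S$. If no side of $S$ is a leaf, then $\Delta_Sg=|S|^{-1/2}(g,h_S)$.

We use the following scale of increasing functions:
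$$
\Psi_0(t):=\Big(\frac t{1+t}\Big)^{3/2},\qquad \Psi_k(t):=\Psi_0(t)(1+t)\log^{k-1}(e+t)\quad(k\ge1),\qquad \psi_k(t):=\frac{\Psi_k(t)}{t^2}.
$$
They satisfy $\Psi_k\le\Psi_{k+1}\le\Phi_{k+1}$ and
\begin{equation}\label{growth}
\Psi_k(at)\le C_ka^{3/2}\Psi_k(t),\qquad a\ge1.
\end{equation}
An expression $U^2\psi_k(F)$ with $U=F=0$ is understood to be $0$.

\subsection{The main inequality}

Quadratic Bellman functions such as the next one are standard in weighted theory; compare \cite{NTV}.

\begin{lm}\label{bell1}
Let $f\ge0$ and $g$ be functions on $[0,1)$, and let $\tau>0$. Then
$$
\sum_{J:\ \av f_J\le\tau}|J|(\Delta_Jg)^2\le C\int g^2\frac\tau{\tau+f}.
$$
\end{lm}

\begin{proof}
We may take $\tau=1$. The leaves obviously satisfy the estimate. Consider
$$
B(U,F):=\frac{U^2}{\rho(F)},\qquad \rho(F):=2+F-\frac1{1+F}.
$$
The function $\rho$ is concave, $1+F\le\rho(F)\le2+F$, and $\rho''\le-c$ on $[0,2]$. For $|b|\le F$ write $\rho(F\pm b)=\bar\rho\pm\sigma$. A direct computation gives
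$$
D:=\frac{B(U+a,F+b)+B(U-a,F-b)}2-B(U,F)
=U^2\Big(\frac1{\bar\rho}-\frac1{\rho(F)}\Big)+\frac{\bar\rho}{\bar\rho^2-\sigma^2}\Big(a-\frac{U\sigma}{\bar\rho}\Big)^2.
$$
Hence $D\ge0$. If $F\le1$, then $\rho(F)-\bar\rho\ge cb^2$ and $|\sigma|\le2|b|$, while all the values of $\rho$ involved lie in $[1,4]$. In that case
$$
a^2\le2(a-U\sigma/\bar\rho)^2+CU^2b^2\le CD.
$$
Apply this with $(U,F,a,b)=(\av g_J,\av f_J,\Delta_Jg,\Delta_Jf)$. The sum of the terms $|J|D$ over all non-leaves telescopes, and it is at most $\int B(g,f)$.
\end{proof}

\subsection{Several parameters}

\begin{thm}\label{energy}
Let $|g|\le f$. In one variable, for every $k\ge0$,
\begin{equation}\label{step}
\sum_J|J|(\Delta_Jg)^2\psi_k(\av f_J)\le C_k\int g^2\psi_{k+1}(f).
\end{equation}
In $d\ge1$ variables,
\begin{equation}\label{E}
\sum_{S:\ \av f_S\le1}|S|(\Delta_Sg)^2\le C\int\Phi_d(f).
\end{equation}
\end{thm}

\begin{proof}
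For $F>0$ we have $\psi_k(F)\le4\sum_{m\in\Z}\psi_k(2^m)\one_{\{F\le2^m\}}$. Also, for $t>0$,
$$
\sum_{m\in\Z}\psi_k(2^m)\frac{2^m}{2^m+t}\le\frac1t\sum_{2^m\le t}\frac{\Psi_k(2^m)}{2^m}+\sum_{2^m>t}\frac{\Psi_k(2^m)}{4^m}\le C_k\psi_{k+1}(t).
$$
Here the first sum is estimated directly from the definition of $\Psi_k$, and the second by \eqref{growth}. So \eqref{step} follows from Lemma \ref{bell1}.

Apply \eqref{step} in each variable in turn, with $k=0,\dots,d-1$. This is legitimate because a Haar coefficient of $g$ in some of the variables is dominated by the corresponding average of $f$. We obtain
$$
\sum_S|S|(\Delta_Sg)^2\psi_0(\av f_S)\le C\int g^2\psi_d(f)\le C\int\Psi_d(f).
$$
Since $\psi_0\ge c$ on $(0,1]$, this gives \eqref{E}.
\end{proof}

\section{Haar coefficients of a function whose averages are bounded on a set}\label{second}

To treat shifts of all complexities we need functions $\phi$ with values in $\ell^1_N$. The norm of this space is denoted by $\|\cdot\|$. For $j\in\Z_+^d$ put
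$$
\delta_S^j\phi:=2^{-|j|}\sum_{J\in\ch^jS}\|\Delta_J\phi\|.
$$
This is zero if the model is not deep enough to contain $\ch^jS$. For $f\ge0$ on $[0,1)$ we write $u_J:=\Delta_Jf/\av f_J$, with $u_J=0$ if $\av f_J=0$. Thus $|u_J|\le1$ and
$$
u_J^2\Psi_0(\av f_J)=(\Delta_Jf)^2\psi_0(\av f_J).
$$

\subsection{The main inequality}

\begin{lm}\label{bell2}
Let $\phi\colon[0,1)\to\ell^1_N$, $f\ge0$ and $I\in\D$. Then
$$
\sum_{J\subset I}|J|\,\|\Delta_J\phi\|^2\,\Psi_0(\av f_J)\le C\log^2(eN)\sum_{J\subset I}|J|\,\|\av\phi_J\|^2\,u_J^2\,\Psi_0(\av f_J).
$$
\end{lm}

\begin{proof}
Let $\kappa=1/\log(eN)$, and let $|\cdot|$ be the norm of $\ell_N^{1+\kappa}$. Then $|U|\le\|U\|\le e|U|$. The uniform convexity inequality of \cite{BCL} states that
$$
\tfrac12(|U+a|^2+|U-a|^2)\ge|U|^2+\kappa|a|^2.
$$
The triangle inequality gives $\big||U+a|^2-|U-a|^2\big|\le8|U||a|$. Our second Bellman function is
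$$
B(U,F):=|U|^2\,\Psi_0(F).
$$

For $F>0$ and $|u|\le1$ write $\Psi_0(F(1\pm u))=P\pm P'$. Then
$$
P\ge\tfrac12\Psi_0(F),\qquad |P-\Psi_0(F)|\le Cu^2\Psi_0(F),\qquad |P'|\le C|u|\Psi_0(F).
$$
The first bound is monotonicity. The other two follow from \eqref{growth} if $|u|\ge1/2$. For smaller $u$ they follow from Taylor's formula, since $t|\Psi_0'(t)|+t^2|\Psi_0''(t)|\le C\Psi_0(t)$. Therefore
\begin{align*}
&\tfrac12\big[B(U+a,F(1+u))+B(U-a,F(1-u))\big]-B(U,F)\\
&\qquad\ge\Psi_0(F)\Big(\frac\kappa2|a|^2-Cu^2|U|^2-C|u||U||a|\Big)
\ge\Psi_0(F)\Big(\frac\kappa4|a|^2-\frac C\kappa u^2|U|^2\Big).
\end{align*}
For $F=0$ all terms vanish.

Take $(U,F,a,u)=(\av\phi_J,\av f_J,\Delta_J\phi,u_J)$, multiply by $|J|$, and sum over the non-leaves $J\subset I$. The left side telescopes to at most $\int_IB(\phi,f)$. On a leaf with $f>0$ we have $\Delta_J\phi=\av\phi_J$ and $u_J=1$. So both this integral and the leaf terms of the sum to be estimated are controlled by the leaf terms on the right side of the lemma.
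\end{proof}

\subsection{Arbitrary complexity}

Fix an integer $j\ge0$. For $L\in\D$, let $\mathcal P_L$ be the partition of $L$ into intervals of length $2^{-j-1}|L|$, or into leaves if those intervals are too small to belong to $\D$. Put
$$
m_L(\phi):=\sum_{P\in\mathcal P_L}\frac{|P|}{|L|}\,\|\av\phi_P\|\ \ge\ \|\av\phi_L\|.
$$

\begin{lm}\label{compl}
Under the assumptions of Lemma \ref{bell2},
$$
\sum_{K\subset I}|K|(\delta_K^j\phi)^2\Psi_0(\av f_K)\le C(1+j+\log_2N)^2\sum_{L\subset I}|L|\,m_L(\phi)^2(\Delta_Lf)^2\psi_0(\av f_L).
$$
\end{lm}

\begin{proof}
Fix $K$ with $\av f_K>0$. Call $J\in\ch^jK$ good if $\av f_J\ge\frac12\av f_K$, and bad otherwise. By the Cauchy--Schwarz inequality and \eqref{growth},
$$
|K|\Big(2^{-j}\sum_{J\text{ good}}\|\Delta_J\phi\|\Big)^2\Psi_0(\av f_K)\le C\sum_{J\in\ch^jK}|J|\,\|\Delta_J\phi\|^2\Psi_0(\av f_J).
$$
The sum of these terms over $K\subset I$ is estimated by Lemma \ref{bell2}.

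Let $\mathcal L(K)$ consist of the intervals $L\subset K$ with $|L|>2^{-j}|K|$ and $\av f_L\ge\frac12\av f_K$. Given a bad $J$, descend from $K$ towards $J$ until the average of $f$ first falls below $\frac12\av f_K$. All intervals $L$ passed before that moment belong to $\mathcal L(K)$, and $\prod(1-|u_L|)<\frac12$ over them. Hence
$$
\sum_{L\in\mathcal L(K),\ L\supset J}|u_L|\ge\frac12.
$$
Next, if $L\in\mathcal L(K)$, then every $J\in\ch^jK$ inside $L$ is a union of members of $\mathcal P_L$, and so are its halves unless it is a leaf. Thus the sum of $|J|\,\|\Delta_J\phi\|$ over these $J$ is at most $|L|m_L(\phi)$. Consequently,
$$
2^{-j}\sum_{J\text{ bad}}\|\Delta_J\phi\|\le2\sum_{L\in\mathcal L(K)}\frac{|L|}{|K|}|u_L|\,m_L(\phi).
$$
Since $\sum_{L\in\mathcal L(K)}|L|\le j|K|$, we get
$$
|K|\Big(2^{-j}\sum_{J\text{ bad}}\|\Delta_J\phi\|\Big)^2\Psi_0(\av f_K)\le Cj\sum_{L\in\mathcal L(K)}|L|\,m_L(\phi)^2u_L^2\,\Psi_0(\av f_L).
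$$
Each $L$ belongs to $\mathcal L(K)$ for at most $j$ intervals $K$, and the lemma follows.
\end{proof}

\subsection{From one function to two}

The right side of Lemma \ref{compl} contains a Haar coefficient of $f$ as well as its average. The next observation brings such an expression back within reach of an induction hypothesis about a single function.

\begin{lm}\label{two}
Let $E\subset[0,1)^d$ and $\beta_S\ge0$. Assume that
$$
\sum_S\beta_S\Psi_0(\av{\eta}_S)\le A\int\Psi_k(\eta)
$$
for every $\eta\ge0$ vanishing outside $E$. If $|g|\le f$ and $f$ vanishes outside $E$, then
$$
\sum_S\beta_S\av g_S^2\,\psi_0(\av f_S)\le C_kA\int g^2\psi_k(f).
$$
\end{lm}

\begin{proof}
For $U\ge0$, $F>0$ and $l\ge0$, the substitution $t=sU/F$ gives
\begin{equation}\label{layer}
\int_0^\infty\Psi_l\Big(\Big(\frac Ut-F\Big)_+\Big)\,t\,dt=\frac{U^2}{F^2}\int_0^1\Psi_l\Big(F\Big(\frac1s-1\Big)\Big)\,s\,ds\asymp_l U^2\psi_l(F).
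\end{equation}
The lower bound comes from $s\le1/2$. The upper bound comes from \eqref{growth} and the integrability of $s^{-1/2}$.

Apply the assumption to $\eta_t=(|g|/t-f)_+$, noting that $\av{\eta_t}_S\ge(|\av g_S|/t-\av f_S)_+$. Integrate against $t\,dt$, and use \eqref{layer} on both sides.
\end{proof}

\subsection{Several parameters}

\begin{thm}\label{cacc}
Let $f\ge0$ on $[0,1)^d$. Let $\{\phi_\al\}$ be a finite family of $\ell^1_N$-valued functions, and let $R_\al$ be rectangles. Assume that
\begin{equation}\label{hyp}
\sum_{\al:\ R_\al\supset S}\av{\|\phi_\al\|}_S^2\le1\qquad\text{whenever }\av f_S>0.
\end{equation}
Then for every $j\in\Z_+^d$, with $\Lambda=1+|j|+\log_2N$,
$$
\sum_\al\sum_{S\subset R_\al}|S|\,(\delta_S^j\phi_\al)^2\,\Psi_0(\av f_S)\le C_d\Lambda^{2d}\int\Psi_d(f).
$$
\end{thm}

\begin{proof}
We use induction on $d$. For $d=0$ the space is a single point, and the claim is just \eqref{hyp}. For $d\ge1$ write
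$$
x=(x',z),\qquad S=S'\times K,\qquad R_\al=R'_\al\times I_\al,\qquad j=(j',j_d).
$$
For $L\in\D$ put $f_L(x')=\av{f(x',\cdot)}_L$ and $g_L(x')=\Delta_Lf(x',\cdot)$, so that $|g_L|\le f_L$. With the partition $\mathcal P_L$ corresponding to $j_d$, define
$$
\phi_{\al,L}(x'):=\Big(\frac{|P|}{|L|}\av{\phi_\al(x',\cdot)}_P\Big)_{P\in\mathcal P_L}.
$$
This function takes values in an $\ell^1$ space of dimension at most $N2^{j_d+1}$, and
\begin{equation}\label{inherit}
\av{\|\phi_{\al,L}\|}_{S'}\le\av{\|\phi_\al\|}_{S'\times L}.
\end{equation}

Fix $\al$ and $S'\subset R'_\al$. Consider the function of one variable
$$
\Xi(z):=\big(2^{-|j'|}\Delta_{J'}\phi_\al(\cdot,z)\big)_{J'\in\ch^{j'}S'},
$$
with values in $\ell^1$ of dimension $N2^{|j'|}$. Directly from the definitions,
$$
\delta_K^{j_d}\Xi=\delta^j_{S'\times K}\phi_\al,\qquad m_L(\Xi)=\delta^{j'}_{S'}\phi_{\al,L}.
$$
Apply Lemma \ref{compl} on $I_\al$ to $\Xi$ and $z\mapsto\av{f(\cdot,z)}_{S'}$. Multiply by $|S'|$ and sum over $\al$ and $S'$. The sum in the theorem is then at most
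\begin{equation}\label{peel}
C\Lambda^2\sum_L|L|\sum_{S'}\beta^L_{S'}\av{g_L}_{S'}^2\,\psi_0(\av{f_L}_{S'}),\qquad
\beta^L_{S'}:=|S'|\sum_{\al:\ R_\al\supset S'\times L}(\delta^{j'}_{S'}\phi_{\al,L})^2.
\end{equation}

Now fix $L$, and let $\eta\ge0$ vanish outside $\{f_L>0\}$. If $\av\eta_{S'}>0$, then $\av f_{S'\times L}>0$. By \eqref{inherit}, the family of those $\phi_{\al,L}$, $R'_\al$ for which $I_\al\supset L$ satisfies \eqref{hyp} with $\eta$ in place of $f$. The induction hypothesis gives
$$
\sum_{S'}\beta^L_{S'}\Psi_0(\av\eta_{S'})\le C(\Lambda+1)^{2d-2}\int\Psi_{d-1}(\eta).
$$
Hence, by Lemma \ref{two}, the expression \eqref{peel} does not exceed
$$
C\Lambda^{2d}\int\sum_L|L|\,g_L(x')^2\,\psi_{d-1}(f_L(x'))\,dx'.
$$
Finally, \eqref{step} in the variable $z$, with $g=f$, bounds this by $C\Lambda^{2d}\int\Psi_d(f)$.
\end{proof}

\subsection{Passage to $\R^n$}

Fix a dyadic grid on $\R^n$. The quantities $\Delta_K$ and $\delta^j_K$ are defined as before, now without leaves.

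\begin{cor}\label{global}
Let $f,g$ be locally integrable functions on $\R^n$, and let $s,b>0$. Then
\begin{equation}\label{GE}
\sum_{K:\ \av{|f|}_K\le s}|K|(\delta_K^if)^2\le C(1+|i|)\,s^2\int\Phi_n(|f|/s).
\end{equation}
If $\av{|g|}_K\le b$ for every grid rectangle $K$ with $\av{|f|}_K>0$, then
\begin{equation}\label{GC}
\sum_{K:\ \av{|f|}_K>s}|K|(\delta_K^jg)^2\le C(1+|j|)^{2n}\,b^2\int\Phi_n(|f|/s).
\end{equation}
\end{cor}

\begin{proof}
We may take $s=b=1$ and consider only finitely many $K$. They lie in finitely many disjoint large rectangles of the grid, each of which we identify with $[0,1)^n$. Replace $f$, $|f|$ and $g$ by their conditional expectations at a sufficiently fine scale. This does not change the sums to be estimated. Since $\Phi_n$ is convex, it does not increase $\int\Phi_n(|f|)$. Now \eqref{GC} follows from Theorem \ref{cacc} for a single scalar function, and \eqref{GE} with $i=0$ follows from \eqref{E}.

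For general $i$, let $\av{|f|}_K\le1$. The Cauchy--Schwarz inequality gives
$$
|K|(\delta_K^if)^2\le2\sum_{I\in\ch^iK}\frac{|I|(\Delta_If)^2}{1+\av{|f|}_I},
$$
and $\av{|f|}_I\le2^{|i|}$ in this sum. By the case $i=0$, the left side of \eqref{GE} is thus at most
$$
4\sum_{m=0}^{|i|}2^{-m}\sum_{I:\ \av{|f|}_I\le2^m}|I|(\Delta_If)^2\le C\sum_{m=0}^{|i|}2^m\int\Phi_n(2^{-m}|f|)\le C(1+|i|)\int\Phi_n(|f|).\qedhere
$$
\end{proof}

\section{The exceptional set}\label{exc}

As in one parameter, the set where $Mf$ is large has to be removed first. We need the following estimate of its weighted measure.

\begin{lm}\label{FSlemma}
For every weight $w$ and every locally integrable $f$ on $\R^n$,
$$
w\{Mf>1\}\le C\int\Phi_n(|f|)\,Mw.
$$
\end{lm}

For $n=1$ this is the inequality of \cite{FS}. For $w=1$ it is the strong maximal theorem \cite{JMZ, CF}. We use both of these cases. The versions in \cite{Mi, LP} assume $w\in A_\infty$ and have constants depending on $w$, and the one in \cite{ST} involves an additional maximal operator. They do not suffice here, so we derive the lemma from Theorems \ref{energy} and \ref{cacc}.

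\subsection{Rectangles of low density}

We return to the finite model. The next lemma is a form of Solyanik's estimate \cite{So}.

\begin{lm}\label{sol}
Let $A\subset\Om\subset[0,1)^d$ and $m\ge0$. The part of $A$ covered by rectangles $S\subset\Om$ with $\av{\one_A}_S\le2^{-m}$ has measure at most $C2^{-m/d}|\Om|$.
\end{lm}

\begin{proof}
Put $\tau=2^{(1-m)/d}$. We may assume that $\tau\le1/2$. Let $M_s$ be the dyadic maximal operator in the $s$-th variable, and set
$$
B_0=\Om\setminus A,\qquad B_s=\{M_s\one_{B_{s-1}}\ge1-\tau\},\quad s=1,\dots,d.
$$
Then $B_s\supset B_{s-1}$ and $|B_s|\le|B_{s-1}|/(1-\tau)$. Hence $|B_d\setminus B_0|\le C\tau|\Om|$, and it suffices to show that each rectangle $S$ in question lies in $B_d$.

Let $Z_0=S\cap A$. Let $Z_s$ be the union of those sections of $S$ parallel to the $s$-th axis in which $Z_{s-1}$ has density greater than $\tau$. By induction, $S\setminus Z_s\subset B_s$, and membership in $Z_s$ does not depend on the first $s$ coordinates of a point of $S$. Also $|Z_s|\le|Z_{s-1}|/\tau$. Thus $Z_d$ is either empty or equal to $S$, and $|Z_d|\le|S|/2$. So it is empty.
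\end{proof}

\subsection{Exponential integrability of the overlap}

\begin{lm}\label{overlap}
Let $d\ge1$ and $E\subset[0,1)^d$. Let $\phi_\al\ge0$ and rectangles $R_\al$ form a finite family with the following properties.

1) For each $S$, at most one $\phi_\al$ with $R_\al\supset S$ is not identically zero on $S$.

2) If $S$ meets $E$, then $\av{\phi_\al}_S\le1$ for all $\al$.

\noindent Put $\Om=\bigcup R_\al$ and $V=\sum_\al\av{\phi_\al}_{R_\al}\one_{R_\al}$. Then $\int_{E\cap\Om}\exp(cV^{1/d})\le C|\Om|$.
\end{lm}

\begin{proof}
In one variable, Parseval's identity reads $|I|\av\phi_I\av g_I=\sum_{J\subset I}\pm|J|\,\Delta_J\phi\,\Delta_Jg$, with the plus sign for leaves and the minus sign otherwise. Use it in every variable, and take property 1) into account. For $A\subset E\cap\Om$ we get
$$
\int_AV\le\sum_{S\subset\Om}|S|\,a_S\,|\Delta_S\one_A|,\qquad a_S^2:=\sum_{\al:\ R_\al\supset S}(\Delta_S\phi_\al)^2.
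$$

For $m\ge0$ let $\cS_m$ consist of the rectangles $S\subset\Om$ with $2^{-m-1}<\av{\one_A}_S\le2^{-m}$. Let $A_m$ be the part of $A$ which they cover. The function $f=2^m\one_{A_m}$ has averages in $(1/2,1]$ on these rectangles, and it satisfies \eqref{hyp}. So \eqref{E} and Theorem \ref{cacc} give
$$
4^m\sum_{S\in\cS_m}|S|(\Delta_S\one_A)^2+\sum_{S\in\cS_m}|S|a_S^2\le C2^m(m+1)^{d-1}|A_m|.
$$
By the Cauchy--Schwarz inequality and Lemma \ref{sol},
$$
\int_AV\le C\sum_{m\ge0}(m+1)^{d-1}\min(|A|,2^{-m/d}|\Om|)\le C|A|\log^d\frac{e|\Om|}{|A|}.
$$
For $A=E\cap\{V>t\}$ this yields $|A|\le e|\Om|\exp(-(t/C)^{1/d})$, which proves the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{FSlemma}}

Let $n\ge2$ and $f\ge0$. By the one-third trick, $M$ is dominated by a constant times the maximum of finitely many dyadic strong maximal operators. It is therefore enough to estimate $w(\Om)$, where $\Om$ is a finite union of rectangles $R_\al$ of one grid with $\av f_{R_\al}>1$.

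Taking conditional expectations as in Corollary \ref{global}, we pass to the finite model. Let $v$ be the dyadic strong maximal function of $w$ in this model. It is constant on products of leaves and is dominated by the original $Mw$. So, by Jensen's inequality, it suffices to prove $w(\Om)\le C\int\Phi_n(f)v$. We may assume that $v>0$.

Write $R_\al=I_\al\times R'_\al$ and, following C\'ordoba and R.~Fefferman \cite{CF}, enumerate the rectangles so that $|I_\al|$ does not increase. Then
$$
R_\al\setminus\bigcup_{\beta<\al}R_\beta=I_\al\times G_\al,\qquad G_\al=R'_\al\setminus\bigcup_{\beta<\al,\ I_\beta\supset I_\al}R'_\beta.
$$
Put $\phi_\al(x')=\one_{G_\al}(x')\av{w(\cdot,x')}_{I_\al}$ and $c_\al=\av{\phi_\al}_{R'_\al}$. Thus $w(\Om)=\sum_\al c_\al|R_\al|$.

For $k\in\Z$ let $f_k=f\one_{\{2^k<v\le2^{k+1}\}}$. Let $\mathcal A_k$ be the set of those $\al$ for which $\av{f\one_{\{v>2^k\}}}_{R_\al}>1/2$, and put
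$$
\Om_k=\bigcup_{\al\in\mathcal A_k}R_\al,\qquad V_k=\sum_{\al\in\mathcal A_k}c_\al\one_{R_\al}.
$$
Each $\al$ belongs to $\mathcal A_k$ exactly for $k\le k_\al$, with some finite $k_\al$. Since $\al\notin\mathcal A_{k_\al+1}$, we have $\sum_{k\le k_\al}\av{f_k}_{R_\al}\ge1/2$. Therefore
\begin{equation}\label{median}
w(\Om)\le2\sum_k\int f_kV_k.
\end{equation}

Fix $k$ and the first coordinate $x_1$. Consider the functions $2^{-k-1}\phi_\al$ and the rectangles $R'_\al$ with $\al\in\mathcal A_k$ and $x_1\in I_\al$. They have property 1) of Lemma \ref{overlap}: if $\beta<\al$ are two such indices, then $I_\beta\supset I_\al$, and so $\phi_\al=0$ on $R'_\beta$. They have property 2) with $E=\{x':v(x_1,x')\le2^{k+1}\}$, because $\av{\phi_\al}_{S'}\le\av w_{I_\al\times S'}\le v(x_1,x')$ for $x'\in S'$. Apply the lemma with $d=n-1$ and integrate in $x_1$:
$$
\int_{\Om_k\cap\{v\le2^{k+1}\}}\exp\big(c(2^{-k-1}V_k)^{1/(n-1)}\big)\le C|\Om_k|.
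$$

Now use the elementary inequality $ab\le C\Phi_n(a)+C\exp(cb^{1/(n-1)})$, valid for $a,b\ge0$, and then the strong maximal theorem. We obtain
$$
\int f_kV_k\le C2^k\Big(\int\Phi_n(f_k)+|\Om_k|\Big)\le C2^k\int_{\{v>2^k\}}\Phi_n(f).
$$
Summation over $k$ in \eqref{median} finishes the proof. \qed

\section{Weighted estimate. Arbitrary weights}\label{arb}

We now prove Theorem \ref{MW}. We may take $\la=1$. By monotone convergence we may assume that $w$ is bounded and not identically zero. Then $v:=M_\Theta w$ is positive and bounded, and $Mw\le v$ by Jensen's inequality. Let
$$
X:=\int\Phi_n(|f|)\,v<\infty.
$$
By Lemma \ref{FSlemma}, $w\{Mf>1\}\le CX$. It remains to show that $w(G)\le Cc_\Theta X$ for every bounded measurable set $G\subset\{|Tf|>1,\ Mf\le1\}$.

Put $g=w\one_G\operatorname{sign}Tf$, so that $w(G)\le(Tf,g)$. Every cancellative shift satisfies
$$
|(\Sh^{ij}f,g)|\le\sum_K|K|\,\delta_K^if\,\delta_K^jg.
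$$
We claim that, for every grid and with $\Lambda=1+|i|+|j|$,
\begin{equation}\label{claim}
\sum_K|K|\,\delta_K^if\,\delta_K^jg\le C\Lambda^{n+1}\Big(c_\Theta X+\sqrt{Xw(G)}\Big).
\end{equation}
Together with \eqref{rep} this gives $w(G)\le Cc_\Theta X+C\sqrt{Xw(G)}$. Since $w(G)<\infty$, the theorem follows.

\subsection{The decomposition}

For $k,l\in\Z$ put
$$
f_k=f\one_{\{2^k<v\le2^{k+1}\}},\qquad X_k=2^k\int\Phi_n(|f_k|),\qquad G_l=G\cap\{2^l<w\le2^{l+1}\},\qquad g_l=g\one_{G_l}.
$$
Then $\sum X_k\le X$ and $\sum w(G_l)=w(G)$. For $m\ge0$ let
$$
\cS_{k,m}:=\{K:\ 2^{-m-1}<\av{|f_k|}_K\le2^{-m}\}.
$$
Only rectangles that meet $G$ contribute to \eqref{claim}, and $\av{|f|}_K\le1$ on those. So the left side of \eqref{claim} is at most
\begin{equation}\label{split}
\sum_{m\ge0}\sum_k\sum_{K\in\cS_{k,m}}|K|\,\delta_K^if_k\,\delta_K^jg.
\end{equation}
Since $\Phi_n(2^mt)\le C2^m(m+1)^{n-1}\Phi_n(t)$, inequality \eqref{GE} gives
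\begin{equation}\label{fside}
\sum_{K\in\cS_{k,m}}|K|(\delta_K^if_k)^2\le C\Lambda\,2^{-m-k}(m+1)^{n-1}X_k.
\end{equation}

As in \cite{DLR}, we cut the weight at a height which is doubly exponential in $m$. Let $N_m=2^{\lfloor m/(2n+2)\rfloor}$. In the $(k,m)$ term of \eqref{split} write
$$
g=g^{k,m}+\sum_{l\le k+N_m}g_l,\qquad g^{k,m}:=g\one_{\{w>2^{k+1+N_m}\}},
$$
and use the subadditivity of $\delta_K^j$.

\subsection{Large values of the weight}

If $\av{|f_k|}_K>0$, then $K$ contains a point where $v\le2^{k+1}$. Therefore $\av{\Theta(2^{-k-1}w)}_K\le1$. As $\Theta(t)/t$ does not decrease, it follows that
$$
\av{|g^{k,m}|}_K\le2^{k+1}\gamma_m,\qquad\gamma_m:=\frac{2^{N_m}}{\Theta(2^{N_m})}.
$$
This is the assumption of \eqref{GC} for the pair $f_k$, $g^{k,m}$. Thus
$$
\sum_{K\in\cS_{k,m}}|K|(\delta_K^jg^{k,m})^2\le C\Lambda^{2n}\gamma_m^2\,2^{m+k}(m+1)^{n-1}X_k.
$$
Combine this with \eqref{fside} by the Cauchy--Schwarz inequality. The total contribution of the functions $g^{k,m}$ to \eqref{split} is at most
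$$
C\Lambda^{n+1}\sum_{m\ge0}(m+1)^{n-1}\gamma_m\sum_kX_k\le C\Lambda^{n+1}c_\Theta X.
$$

\subsection{Moderate values of the weight}

Put $\vartheta_s=2^{s/2}$ for $s\le0$, and $\vartheta_s=s^{(n-1)/2}$ for $s\ge1$. We have
\begin{equation}\label{gside}
\sum_{K\in\cS_{k,m}}|K|(\delta_K^jg_l)^2\le C\Lambda\,2^k\,\vartheta_{l-k}^2\,w(G_l).
\end{equation}
Indeed, by Bessel's inequality the left side is at most $\int g_l^2\le2^{l+1}w(G_l)$, which settles the case $l\le k$. If $l>k$, note that $\av{|g_l|}_K\le\av w_K\le2^{k+1}$ for $K\in\cS_{k,m}$. Then \eqref{GE}, applied to $g_l$ with $s=2^{k+1}$, bounds the left side by
$$
C\Lambda\,4^{k+1}\int\Phi_n(2^{-k-1}|g_l|)\le C\Lambda\,2^k\log^{n-1}(e+2^{l-k})\,w(G_l).
$$

By \eqref{fside} and \eqref{gside}, the contribution of the functions $g_l$ to \eqref{split}, for a fixed $m$, is at most
$$
C\Lambda\,2^{-m/2}(m+1)^{(n-1)/2}\sum_{k,l:\ l-k\le N_m}\sqrt{X_k}\;\vartheta_{l-k}\sqrt{w(G_l)}.
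$$
By Young's convolution inequality the double sum does not exceed
$$
\sqrt{Xw(G)}\sum_{s\le N_m}\vartheta_s\le CN_m^{(n+1)/2}\sqrt{Xw(G)}\le C2^{m/4}\sqrt{Xw(G)}.
$$
The resulting series in $m$ converges. This proves \eqref{claim} and Theorem \ref{MW}. \qed

\section{Weighted estimate. The $A_1$ case}\label{a1}

Let $M_rw=(M(w^r))^{1/r}$, which corresponds to $\Theta(t)=t^r$. For $r>1$ and this $\Theta$,
$$
c_\Theta=1+\sum_{q\ge0}(q+1)^{n-1}2^{-(r-1)2^q}\le C\log^n\Big(e+\frac1{r-1}\Big).
$$

Suppose that $[w]_{A_1}\le Q$, and put $r=1+1/(2^{n+1}Q)$. The sharp reverse H\"older inequality of \cite{LOP1} gives $\av{w^r}_R^{1/r}\le2Q\essinf_Rw$ for every cube $R$. Our characteristic does not change under separate dilations of the coordinates, so the same holds for every rectangle. Thus
\begin{equation}\label{RH}
M_rw\le2Qw\quad\text{almost everywhere}.
\end{equation}
Theorem \ref{A1} now follows from Theorem \ref{MW}. \qed

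\section{The blow-up. Estimates from below}\label{low}

We use the main theorem of \cite{LNO}: for every $q\ge1$ there is a weight $w$ on $\R$ with $[w]_{A_1}\le q$ such that
$$
\|H\|_{L^1(w)\to L^{1,\infty}(w)}\ge cq\log(e+q).
$$
A tensor power of an extremal function is not immediately useful, because $\Phi_n$ charges extra for large values. So we first change both the function and the weight to make the function bounded.

\subsection{A bounded extremal function}

\begin{lm}\label{bdd}
For every sufficiently large $q$ there are a weight $\tilde w$ on $\R$ and a nonzero compactly supported function $g$ such that $[\tilde w]_{A_1}\le150q$, $|g|\le5$, and
$$
\tilde w\{|Hg|>1/2\}\ge cq\log q\int|g|\,\tilde w.
$$
\end{lm}

\begin{proof}
Take the weight $w$ above. By density and homogeneity there is a nonzero bounded compactly supported $f$ with
$$
w\{|Hf|>1\}\ge cq\log q\cdot Y,\qquad Y:=\int|f|w.
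$$
The set $O=\{Mf>1\}$ is open and bounded, and $w(O)\le CqY$ by \cite{FS}. Decompose $O$ into Whitney intervals $I$, with $|I|\le\dist(I,O^c)\le4|I|$. Then $\av{|f|}_I\le5$. Put $w_I=\essinf_Iw$ and
$$
g=f\one_{O^c}+\sum_I\av f_I\one_I,\qquad\tilde w=w\one_{O^c}+\sum_Iw_I\one_I.
$$
Clearly $|g|\le5$, $\tilde w\le w$, and $\int|g|\tilde w\le Y$.

The function $f-g$ has mean zero on each $I$ and vanishes outside $O$. Denoting the center of $I$ by $x_I$, we get
$$
\int_{O^c}|H(f-g)|\,w\le C\sum_I\int_I|f|\cdot\int_\R\frac{|I|\,w(x)\,dx}{|I|^2+|x-x_I|^2}\le Cq\sum_Iw_I\int_I|f|\le CqY.
$$
Since $\tilde w=w$ outside $O$, it follows that
$$
\tilde w\{|Hg|>1/2\}\ge(cq\log q-Cq)Y.
$$
For large $q$ this is the required inequality, and it also shows that $g\ne0$.

It remains to estimate $M\tilde w$. Outside $O$ we have $M\tilde w\le Mw\le q\tilde w$ almost everywhere. Let $x$ belong to a Whitney interval $I$, and let $J\ni x$ be any interval. If $|J|\ge|I|/2$, then $I\subset5J$, and
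$$
\av{\tilde w}_J\le5\av w_{5J}\le5qw_I.
$$
If $|J|<|I|/2$, then $J\subset O$, and every Whitney interval $I'$ meeting $J$ satisfies $|I'|\ge|I|/10$ and $I'\subset15I$. For such $I'$ we have $w_{I'}\le150\av w_{15I}\le150qw_I$. In both cases $\av{\tilde w}_J\le150q\,\tilde w(x)$.
\end{proof}

\subsection{Proof of Theorem \ref{below}}

The upper bound in 1) is Theorem \ref{A1}. Since $\varphi_n$ is positive and nondecreasing, it is enough to prove the lower bound for large $Q$. Apply Lemma \ref{bdd} with $q=Q^{1/n}/150$, and let
$$
W(x)=\tilde w(x_1)\cdots\tilde w(x_n),\qquad F(x)=g(x_1)\cdots g(x_n).
$$
Then $[W]_{A_1}\le Q$ and $|F|\le5^n$. The set $\{|H^{\otimes n}F|>2^{-n}\}$ contains the $n$-th Cartesian power of $\{|Hg|>1/2\}$. Therefore
$$
W\{|H^{\otimes n}F|>2^{-n}\}\ge c(q\log q)^n\int|F|\,W\ge cQ\log^nQ\int\Phi_n(2^n|F|)\,W.
$$
This proves 1).

For 2) we compare $M_\Theta$ with $M_r$, an idea taken from \cite{CLO}. Let $r=1+1/(2^{n+1}Q)$ and
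$$
\kappa(Q):=\sup_{t\ge1}\frac{\Theta(t)}{t^r}\ge1.
$$
We have $\sup_{t\ge e^e}t^{1-r}(\log\log t)^n\le C\log^n(e+Q)$. So the assumption on $\Theta$ implies that $\kappa(Q)=o(\log^nQ)$ as $Q\to\infty$.

Next, $\Theta(t)\le t+\kappa(Q)t^r$ for all $t\ge0$, which gives $M_\Theta w\le2\kappa(Q)M_rw$. By \eqref{RH}, $M_\Theta w\le4Q\kappa(Q)w$ whenever $[w]_{A_1}\le Q$. If \eqref{mw} held with a finite constant, we would get $\varphi_n(Q)=o(Q\log^nQ)$. This contradicts 1). \qed

\end{document}
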